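# Lagrangian tori in $\mathbb C^n$ are smoothly unknotted for $n\ge5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lagrangian embedding of the $n$-torus in $\mathbb C^n$, $n\ge 5$, is smoothly isotopic to the product embedding. Neither monotonicity nor unobstructedness is assumed. In $\mathbb C^4$ there are exactly two smooth isotopy classes of Lagrangian tori, and in $\mathbb C^3$ every Lagrangian torus is standard up to a local Haefliger knot. These results follow from a linking theorem valid in all dimensions: of two disjoint Lagrangian tori, at least one is null-homologous in the complement of the other. The proof uses the bar lengths of a curved Floer complex over a skew field of differential operators.

## 1. Introduction

The problem of Lagrangian knots goes back to Arnold [Ar] and is surveyed in [PS]. Its smooth version asks which isotopy classes of embeddings contain Lagrangian ones. The basic case is the torus $T^n$ in $\mathbb C^n$, with model
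$$f_0(\theta_1,\dots,\theta_n)=(e^{i\theta_1},\dots,e^{i\theta_n}).$$
For $n\ge4$, the isotopy classes of embeddings $T^n\to\mathbb C^n$ are in bijection with $\mathbb Z^n$ for odd $n$ and with $(\mathbb Z/2)^n$ for even $n$ [HH]. Each class contains a totally real embedding (see [DE, §1]).

### Previous results

* For $n=2$, Luttinger [Lu] found the first restrictions, and Eliashberg and Polterovich [EP] showed that a Lagrangian torus does not link its push-off. Dimitroglou Rizell, Goodman and Ivrii [DGI] proved that all Lagrangian tori in $\mathbb C^2$ are Lagrangian isotopic. Linking of non-monotone tori in $\mathbb C^2$ is studied in [Co, CD].
* In higher dimensions, Dimitroglou Rizell and Evans [DE] treated *monotone* tori. Of two disjoint monotone tori, the one with the smaller monotonicity constant is null-homologous in the complement of the other. For $n\ge4$ the knot type of a monotone torus is determined by its Lagrangian regular homotopy class, and for odd $n\ge5$ it is standard.
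* Nemirovski [Ne], extending Borrelli [Bo], classified all Lagrangian embeddings of $S^1\times S^{n-1}$ up to smooth isotopy. His method is a surgery exchanging the sphere factor with the cotangent sphere, and it is specific to this manifold.

To my knowledge, no restriction on the knot type of a general Lagrangian torus was known for any $n\ge3$. Such a torus may bound holomorphic discs of Maslov index $\le0$. The moduli spaces used in [DE] then have boundary, and Floer homology need not be defined.

### New results

**Theorem A.** *Let $f\colon T^n\to\mathbb C^n$ be any Lagrangian embedding.*

1. *If $n\ge5$, then $f$ is smoothly isotopic to $f_0$.*
2. *If $n=4$, the smooth isotopy class of $f$ is determined by its Lagrangian regular homotopy class. As submanifolds, the Lagrangian tori in $\mathbb C^4$ form exactly two smooth isotopy classes.*
3. *If $n=3$, then $f$ is smoothly isotopic to the connected sum of $f_0$ with a knot $S^3\subset S^6$. In particular, $f$ is piecewise linearly isotopic to $f_0$.*

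Together with [DGI], this classifies Lagrangian tori in $\mathbb C^n$ up to smooth isotopy for every $n\neq3$. A construction of knotted tori for all even $n$ was proposed in [DE], and is flagged as containing errors in the current arXiv version. By Theorem A and [DGI], the only even $n$ for which such tori exist is $4$. I do not determine whether the knot in part 3 can be smoothly nontrivial. The corresponding question for Lagrangian 3-planes is raised in [PS].

For disjoint closed oriented $n$-dimensional submanifolds $L,L'\subset\mathbb C^n$, let
$$\operatorname{lk}(L';L)\in H_1(L;\mathbb Z)\cong H_n(\mathbb C^n\setminus L;\mathbb Z)$$
be the class of $L'$. It is represented by the intersection of $L$ with a generic chain bounded by $L'$.

Call a closed connected manifold *of Hopf type* if its real cohomology ring is an exterior algebra on generators of odd degree. Examples are tori, products of odd-dimensional spheres and compact connected Lie groups. Spin manifolds are understood to be oriented.

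**Theorem B.**

1. *Let $L_1,\dots,L_r\subset\mathbb C^n$ be disjoint closed connected spin Lagrangians, each either of Hopf type or monotone. They can be numbered so that $\operatorname{lk}(L_i;L_j)$ is torsion whenever $i<j$. In particular, of two disjoint Lagrangian tori, at least one is null-homologous in the complement of the other.*
2. *If $L$ is a Lagrangian torus, the Lagrangian tori in its complement span a subgroup of rank at most one in $H_n(\mathbb C^n\setminus L;\mathbb Z)\cong\mathbb Z^n$.*

For monotone Lagrangians, part 1 needs none of the hypotheses on geodesics and universal covers made in [DE].

**Theorem C.** *Let $N$ be a spin manifold of Hopf type of dimension $n-1\ge1$, and let $M=S^1\times N$. For every Lagrangian embedding $f\colon M\to\mathbb C^n$, the push-off of $f(M)$ along $i\,df(\partial_\theta)$ is torsion in $H_n(\mathbb C^n\setminus f(M);\mathbb Z)$. If $n\ge4$ and $H_1(N;\mathbb Z)$ is torsion-free, then Lagrangian embeddings of $M$ that are homotopic through Lagrangian immersions are smoothly isotopic.*

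### Idea of the proof

Move $L'$ far away from $L$ by a Hamiltonian isotopy. The intersection points trace out loops representing the two linking classes. Hence the signed sum of their actions changes, in total, by the Liouville periods of these classes.

The same signed sum is a sum of bar lengths of the Floer complex. If the Floer differential squares to $T^A$ times an invertible matrix, the bar lengths lie in $[0,A]$, and bars appear or disappear only with length $0$ or $A$. So the total change lies in $A\mathbb Z$. For example, when a circle of area $A$ is pulled out of a larger circle in $\mathbb C$, there is one bar, and its length runs from $0$ to $A$. The number $A$ is a period of just one of the two Lagrangians. For generic Liouville classes this forces one linking class to vanish.

To obtain such a Floer complex for arbitrary tori, we take bounding cochains whose coefficients are differential operators. The obstruction complex then becomes a polynomial de Rham complex, and the Poincaré lemma removes all obstructions of positive degree.

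Noncommutative bounding cochains appear in [CHL, KS], and related views of obstructed Floer theory in [Au, Li]. Bar lengths are the torsion exponents of [FOOO1]; see also [UZ]. Their sum is the valuation of a Reidemeister torsion, in the spirit of [Lee, Su]. The passage from linking to knotting in Section 7 follows [Bo, DE, Ne].

## 2. Input from Floer theory

Holomorphic curves enter only through three results of Fukaya, Oh, Ohta and Ono, stated below. Their proofs use virtual techniques.

### Conventions

For a real algebra $R$, let $\Lambda_0(R)$ be the ring of series $\sum r_iT^{E_i}$ with $r_i\in R$ and $0\le E_1<E_2<\cdots\to\infty$, where $T$ is central. The $E_i$ with $r_i\neq0$ are the *exponents* of the series, and $\operatorname{val}$ is the least exponent. The *energy-zero part* is the coefficient of $T^0$. Put $\Lambda_0=\Lambda_0(\mathbb R)$ and $T^\infty=0$.

All $A_\infty$ structures are $\mathbb Z/2$-graded, possibly curved, and defined over $\Lambda_0$. All structures and maps are *gapped*: the exponents of all their components lie in one closed discrete subset of $[0,\infty)$. We use Koszul signs for the shifted grading, so moving an operation past an odd algebra element produces no sign.

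A *pre-morphism* $f\colon D\to D'$ of $(C,C')$-bimodules is a family of maps
$$f_{r,s}\colon C^{\otimes r}\otimes D\otimes C'^{\otimes s}\to D',\qquad r,s\ge0.$$
The composite $g\circ f$ is obtained by inserting $f$ into the module slot of $g$. Write $f\circ\mathfrak m$ for the signed sum of all insertions of an operation of $C$ or $C'$ into an algebra slot of $f$. The structure maps $\mathfrak n$ of a bimodule satisfy
$$\mathfrak n\circ\mathfrak n+\mathfrak n\circ\mathfrak m=0.$$
Bimodules form a dg category with differential
$$\partial f=\mathfrak n\circ f-(-1)^{|f|}(f\circ\mathfrak n+f\circ\mathfrak m).$$

Let $\lambda$ be the standard Liouville form on $\mathbb C^n$, with $d\lambda=\omega$. For a Lagrangian $L$, put
$$\alpha_L=[\lambda|_L],\qquad \Gamma_L=\alpha_L(H_1(L;\mathbb Z))\subset\mathbb R.$$

Each argument below involves finitely many closed Lagrangians and compactly supported isotopies, and a compatible almost complex structure $J$ that is standard outside a compact set. To apply results stated for closed symplectic manifolds, place all these data inside a large cube and identify opposite faces. Discs and strips in the resulting torus lift to $\mathbb C^n$, so their areas can still be computed using $\lambda$.

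### The three statements

Let $L,L'$ be closed connected spin Lagrangians. We use real coefficients and set the grading variable $e$ of [FOOO1] equal to $1$.

**(F1)** [FOOO1, Theorems A and X]. *There is an $A_\infty$ algebra $C(L)=H^*(L;\mathbb R)\otimes\Lambda_0$ with operations $\mathfrak m_j=\sum_\beta T^{\omega(\beta)}\mathfrak m_{j,\beta}$, $j\ge0$. Here $\beta$ runs over sums of classes of $J$-holomorphic discs, and $\mathfrak m_{j,\beta}$ has degree $2-j-\mu(\beta)$. The energy-zero part is a minimal $A_\infty$ model of the de Rham algebra of $L$.*

**(F2)** [FOOO1, Theorem F, §3.7, §5.1]. *If $L\pitchfork L'$, there is a $(C(L),C(L'))$-bimodule $D(L,L')$, free over $\Lambda_0$ on $L\cap L'$ and graded by intersection signs. When the algebra inputs are real cohomology classes, every exponent in the coefficient of $q$ in $\mathfrak n_{r,s}(\dots,p,\dots)$ is the area of a strip from $p$ to $q$ with boundary on $L$ and $L'$. At energy zero, $\mathfrak n_{1,0}(1,p)=\pm p$.*

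Let $\phi_t$, $t\in[0,1]$, be a Hamiltonian isotopy. Identify $C(\phi_tL')$ with $C(L')$ by transporting all choices by $\phi_t$. Call $t$ *regular* if $L\pitchfork\phi_tL'$, and then put $D_t=D(L,\phi_tL')$.

**(F3)** [FOOO1, §5.3], with the energy estimates of [FOOO2, §§5–6]. *There is a constant $c$ with the following property. For regular $s,t$ and $\varepsilon>c|s-t|$, there are even pre-morphisms $f\colon D_s\to D_t$ and $g\colon D_t\to D_s$, and an odd pre-morphism $h\colon D_s\to D_s$, such that*
$$\partial f=0,\qquad \partial g=0,\qquad g\circ f=T^\varepsilon\,\mathrm{id}+\partial h.$$

These statements concern the curved structures, before any bounding cochain is chosen.

*On the form of (F3).* In the references, the continuation maps cover homotopy equivalences $\mathfrak u,\mathfrak v$ of the pair of algebras. Under our identifications these are homotopic to the identity, by the invariance statement in [FOOO1, Theorem A]. The homotopy between the identity and the composite is a morphism into a path object for $D_s$, covering a homotopy of algebra maps. All these bimodule maps have energy loss bounded by a multiple of the Hofer length, which we remove by multiplying by powers of $T$.

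To obtain (F3), pull all bimodules back to the fixed pair of algebras. The evaluation maps from the path object to $D_s$ and to $(\mathfrak v\mathfrak u)^*D_s$ are quasi-isomorphisms at energy zero. Any such map is invertible up to $\partial$-exact terms: filtering by energy and then by number of inputs shows that the endomorphism complex of its cone is acyclic. So $T^\varepsilon\mathrm{id}$ factors up to homotopy through $\mathfrak u^*D_t$. The same argument, applied to a homotopy from $\mathrm{id}$ to $\mathfrak u$, gives $\mathfrak u^*D_t\simeq D_t$.

## 3. Cochains with differential operators as coefficients

Let $x=(x_1,\dots,x_k)$ with $k\ge0$. Let $\mathcal D_x$ be the ring of differential operators $\sum_\gamma f_\gamma(x)\partial^\gamma$, where the sum is finite and $f_\gamma\in\mathbb R[[x]]$. Extend the operations of $C(L)$ to $H^*(L;\mathbb R)\otimes\Lambda_0(\mathcal D_x)$ by
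$$\mathfrak m_j(c_1P_1,\dots,c_jP_j)=\mathfrak m_j(c_1,\dots,c_j)\,P_1\cdots P_j .$$
The $A_\infty$ relations still hold, because they preserve the order of the inputs.

Let $b$ be an odd element whose energy-zero part has the form $b_0=\sum_ie_ix_i$, with $e_i\in H^{\rm odd}(L;\mathbb R)$. Put
$$\mathfrak m(b)=\sum_{j\ge0}\mathfrak m_j(b,\dots,b).$$
Each coefficient of this series converges $(x)$-adically. Indeed, a term contributing to a fixed power $T^E$ has boundedly many inputs of positive energy, drawn from a finite list. The terms with $j$ inputs are therefore operators of bounded order with coefficients in the ideal $(x)^{j-\mathrm{const}}$. The same bound justifies all similar sums and rearrangements below.

**Definition 3.1.** Such an element $b$ is a *cochain of level* $A\in(0,\infty]$ if its exponents lie in $\Gamma_L$ and one of the following holds:

* $A=\infty$ and $\mathfrak m(b)=0$;
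* $A<\infty$ and $\mathfrak m(b)=T^A\,W\cdot1+(\text{terms of exponent}>A)$ with $0\ne W\in\mathbb R[[x]]$.

A finite level lies in $\Gamma_L$. We will not need the level to be independent of choices.

**Proposition 3.2.** *Suppose that $L$ is of Hopf type, or that all nonconstant $J$-holomorphic discs on $L$ have Maslov index at least $2$. Then $L$ has a cochain of some level.*

*Proof.* In the second case take $k=0$ and $b=0$. For degree reasons $\mathfrak m_0$ is a multiple of $1$.

Now let $H=H^*(L;\mathbb R)$ be exterior on odd classes $e_1,\dots,e_k$. Closed forms representing the $e_i$ define a quasi-isomorphism of dg algebras from $H$ to the de Rham algebra. Minimal models are unique up to $A_\infty$ isomorphism. After changing coordinates by such an isomorphism, we may therefore assume that the only energy-zero operation is
$$\mathfrak m_{2,0}(u,v)=(-1)^{|u|}u\wedge v.$$
Pulling back bimodules along this isomorphism preserves (F2) and (F3).

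Put $b_0=\sum e_ix_i$. The energy-zero part of $\mathfrak m(b_0)$ is $-\sum e_i\wedge e_j\,x_ix_j=0$. The linearisation of $\mathfrak m$ at $b_0$, at energy zero, is the operator on $H\otimes\mathcal D_x$ given by
$$d_0(uP)=\mathfrak m_{2,0}(b_0,uP)+\mathfrak m_{2,0}(uP,b_0)=\sum_i(e_i\wedge u)\,[P,x_i].$$
For $P=\sum f_\gamma\partial^\gamma$, the commutator $[P,x_i]$ is the formal derivative of $P$ with respect to the symbol $\partial_i$. So $(H\otimes\mathcal D_x,d_0)$ is the polynomial de Rham complex in the variables $\partial_1,\dots,\partial_k$ over $\mathbb R[[x]]$. By the Poincaré lemma its cohomology is $\mathbb R[[x]]\cdot1$.

Let $G\subset\Gamma_L$ be the closed discrete monoid generated by the exponents of the $\mathfrak m_j$. Start with $b=b_0$. Suppose inductively that $b$ has exponents in $G$ and that
$$\mathfrak m(b)=T^Eo+\text{higher terms},\qquad E>0,\quad o\ne0.$$
The $A_\infty$ relations give
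$$\sum\mathfrak m_j(b,\dots,b,\mathfrak m(b),b,\dots,b)=0.$$
The coefficient of $T^E$ in this identity is $d_0o=0$. Since $o$ is even, we can write $o=W\cdot1+d_0w$ with $W\in\mathbb R[[x]]$ and $w$ odd. Replace $b$ by $b-T^Ew$. Then
$$\mathfrak m(b)=T^EW\cdot1+\text{higher terms}.$$
If $W\ne0$, we stop with $A=E$. Otherwise we repeat. If this never yields a nonzero $W$, then either $\mathfrak m(b)$ becomes zero or the successive values $E\in G$ tend to infinity. In both cases we obtain a cochain of level $\infty$. ∎

## 4. Bar lengths over a skew field

Let $K$ be a skew field over $\mathbb R$ and let $\mathcal O=\Lambda_0(K)$. Elements of valuation zero are units, and $\mathcal O[T^{-1}]$ is a skew field. We use right modules and write matrices as $f(p)=\sum_q q\,f_{qp}$. When $A=\infty$, read $A\mathbb Z=0$.

An *$A$-complex* is a $\mathbb Z/2$-graded free $\mathcal O$-module $D=D^0\oplus D^1$ of finite rank, with an odd endomorphism $\delta$, such that:

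* if $A<\infty$, then $\delta^2=T^AU$ with $U$ invertible over $\mathcal O$;
* if $A=\infty$, then $\delta^2=0$ and $D[T^{-1}]$ is acyclic.

Any matrix over $\mathcal O$ can be diagonalised by repeatedly clearing the row and column of an entry of least valuation. So for each $j\in\mathbb Z/2$ there is a basis $(u_i)$ of $D^{j+1}$ with
$$\delta(D^j)=\bigoplus_iu_iT^{\ell_i}\mathcal O,\qquad \ell_i\in[0,\infty].\tag{1}$$
Call the finite $\ell_i$ the *bars* of $\delta|_{D^j}$. They do not depend on the basis, since for $r\ge0$ the number of $\ell_i>r$ is the minimal number of generators of $T^r(D^{j+1}/\delta D^j)$. If $A<\infty$, then $T^AD\subset\delta D$, so all $\ell_i$ lie in $[0,A]$.

Let $S_j$ be the sum of the bars of $\delta|_{D^j}$. Define $\tau(D)\in\mathbb R/A\mathbb Z$ by
$$\tau(D)=\begin{cases}S_0 \bmod A&\text{if }A<\infty,\\ S_0-S_1&\text{if }A=\infty.\end{cases}$$

**Lemma 4.1.** *Let $\Gamma\subset\mathbb R$ be a subgroup containing $A\mathbb Z$. Suppose that an $A$-complex $D$ has a homogeneous basis $\mathcal P$ and a function $a\colon\mathcal P\to\mathbb R/\Gamma$ such that all exponents of $\delta_{qp}$ are congruent to $a(p)-a(q)$. Then*
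$$\tau(D)\equiv\sum_{p\in\mathcal P}(-1)^{|p|}a(p)\pmod\Gamma.$$

*Proof.* If $\delta_{qp}\neq0$, its inverse has exponents congruent to $a(q)-a(p)$. Hence the Schur complement
$$\delta_{q'p'}-\delta_{q'p}\,\delta_{qp}^{-1}\,\delta_{qp'}\tag{2}$$
has exponents congruent to $a(p')-a(q')$.

Suppose $A<\infty$. The matrix of $\delta\colon D^0\to D^1$ is square and invertible over $\mathcal O[T^{-1}]$. Clear the row and column of an entry $\delta_{qp}$ of least valuation. This splits off a bar of length $\operatorname{val}\delta_{qp}\equiv a(p)-a(q)$ and leaves the matrix (2). Repeating this uses each basis element exactly once, which proves the formula.

Suppose $A=\infty$ and $D\ne0$. Choose an entry $\delta_{qp}$ of least valuation in the whole matrix of $\delta$, and put $\tilde q=\delta(p)\delta_{qp}^{-1}\in D$. Write $v_q$ for the $q$-coordinate of $v\in D$. The map
$$v\mapsto\tilde q\,v_q+p\,\delta_{qp}^{-1}(\delta v)_q$$
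is a chain retraction, defined over $\mathcal O$, onto the subcomplex spanned by $p$ and $\tilde q$. This direct summand contributes
$$(-1)^{|p|}\operatorname{val}\delta_{qp}\equiv(-1)^{|p|}a(p)+(-1)^{|q|}a(q)$$
to $\tau(D)$. The quotient is an $\infty$-complex with basis $\mathcal P\setminus\{p,q\}$ and differential (2). Induction finishes the proof. ∎

Say that $D$ *$\varepsilon$-factors through* $D'$ if there are even $\mathcal O$-linear maps $f\colon D\to D'$ and $g\colon D'\to D$, and an odd map $h\colon D\to D$, such that
$$f\delta\equiv\delta'f,\qquad g\delta'\equiv\delta g,\qquad gf\equiv T^\varepsilon+\delta h+h\delta\pmod{T^A}.$$

**Lemma 4.2.** *Let $D,D'$ be $A$-complexes of rank at most $m$, each of which $\varepsilon$-factors through the other. Then the distance between $\tau(D)$ and $\tau(D')$ in $\mathbb R/A\mathbb Z$ is at most $4m(2m+1)\varepsilon$.*

*Proof.* Fix $j$. Choose bases $(u_i)$ of $D^{j+1}$ and $(u'_k)$ of $D'^{\,j+1}$ as in (1), with lengths $\ell_i$ and $\ell'_k$. Given real numbers $\varepsilon<r\le s<A-\varepsilon$, put
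$$I=\{i:r\le\ell_i\le s\},\qquad I'=\{k:r-\varepsilon\le\ell'_k\le s+\varepsilon\}.$$
We claim that $|I|\le|I'|$. For $i\in I$ we have four estimates.

* Since $u_iT^{\ell_i}\in\delta D$, we have $f(u_i)T^{\ell_i}\in\delta'D'+T^AD'$. So $\operatorname{val}f_{ki}\ge\min(\ell'_k,A)-\ell_i$. This exceeds $\varepsilon$ if $\ell'_k>s+\varepsilon$.
* In the same way, if $\ell'_k<r-\varepsilon$, then $\operatorname{val}g_{ik}\ge\ell_i-\ell'_k>\varepsilon$.
* The $i$-th row of $\delta h$ has valuation at least $\ell_i>\varepsilon$.
* Since $\delta(u_i)T^{\ell_i}\in\delta^2D\subset T^AD$, the $i$-th column of $h\delta$ has valuation at least $A-\ell_i>\varepsilon$.

Consider the $I\times I$ block of the relation for $gf$. By these estimates,
$$g_{II'}\,f_{I'I}=T^\varepsilon(\mathrm{Id}+B),\qquad\operatorname{val}B>0.$$
The right side is invertible over the skew field $\mathcal O[T^{-1}]$, so $|I|\le|I'|$. The same holds with $D$ and $D'$ exchanged.

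Now mark on the real line the bars of $\delta|_{D^j}$ and $\delta'|_{D'^j}$, the point $0$, and the point $A$ if it is finite. Split the marked points into clusters at the gaps longer than $\varepsilon$. Each cluster has diameter at most $(2m+1)\varepsilon$.

If a cluster contains neither $0$ nor $A$, its convex hull $[r,s]$ satisfies $\varepsilon<r\le s<A-\varepsilon$, and $[r-\varepsilon,s+\varepsilon]$ contains no further marked points. By the claim, this cluster contains equally many bars of $D$ and of $D'$.

Move all bars in each cluster to a single point of that cluster, choosing $0$ or $A$ when possible. The two sums then agree modulo $A\mathbb Z$, and the total movement is at most $2m(2m+1)\varepsilon$. Apply this for $j=0$, and also for $j=1$ if $A=\infty$. ∎

## 5. The linking formula

**Proposition 5.1.** *Let $L,L'\subset\mathbb C^n$ be disjoint closed connected spin Lagrangians with cochains $b,b'$ of levels $A,A'$. Suppose that $A<A'$ or $A=A'=\infty$. Then, for one of the two signs,*
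$$\alpha_L\big(\operatorname{lk}(L';L)\big)\pm\alpha_{L'}\big(\operatorname{lk}(L;L')\big)\in A\mathbb Z .$$

*Proof.* **Step 1: the isotopy.** By cutting off a translation, choose a compactly supported Hamiltonian isotopy $\phi_t$ with $\phi_0=\mathrm{id}$ such that a hyperplane separates $\phi_1L'$ from $L$. Locally, the intersection points of $L$ and $\phi_tL'$ are the critical points of a one-parameter family of functions. After a small perturbation of the isotopy, the only degeneracies are finitely many births and deaths, as in [Fl]. Then
$$Z=\{(t,z)\in[0,1]\times L':\phi_t(z)\in L\}$$
is a transversely cut out, closed, oriented $1$-manifold, and $t\colon Z\to(0,1)$ is a Morse function. In particular, all but finitely many times are regular, and the number of intersection points is bounded.

Define $\pi\colon Z\to L$ and $\pi'\colon Z\to L'$ by $\pi(t,z)=\phi_t(z)$ and $\pi'(t,z)=z$. The trace of $L'$ is a homology from $L'$ to a cycle that bounds in $\mathbb C^n\setminus L$. Hence
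$$\pi_*[Z]=\pm\operatorname{lk}(L';L).$$
Using the trace of $L$ under $\phi_t^{-1}$ in the same way gives
$$\pi'_*[Z]=\pm\operatorname{lk}(L;L').$$

**Step 2: the complexes.** Write $x$ and $y$ for the variables of $b$ and $b'$. The rings $\mathcal D_x$ and $\mathcal D_y$ are commuting subrings of $\mathcal D_{x,y}$. The associated graded ring of $\mathcal D_{x,y}$ for the order filtration is a polynomial ring over $\mathbb R[[x,y]]$. So $\mathcal D_{x,y}$ is a Noetherian domain, and by Ore's theorem it embeds in a skew field $K$. Put $\mathcal O=\Lambda_0(K)$.

Let $\dagger$ be the anti-automorphism of $\mathcal D_y$ that fixes $\mathbb R[[y]]$ and sends each $\partial_i$ to $-\partial_i$. For a pre-morphism $f$, and for $P_i\in\mathcal D_x$ and $Q_i\in\mathcal D_y$, set
$$f_{r,s}(c_1P_1,\dots,c_rP_r,p,c'_1Q_1,\dots,c'_sQ_s)=f_{r,s}(c_1,\dots,c_r,p,c'_1,\dots,c'_s)\,P_1\cdots P_r\,(Q_1\cdots Q_s)^\dagger .$$
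Let $\widehat D_t$ be the free right $\mathcal O$-module on $L\cap\phi_tL'$. A pre-morphism $f$ between the bimodules $D_t$ induces the $\mathcal O$-linear map
$$\hat f(p)=\sum_{r,s\ge0}f_{r,s}(b,\dots,b,p,b',\dots,b').$$
The sum converges as in Section 3. This construction has two properties.

* We have $\widehat{g\circ f}=\hat g\hat f$, because the $P_i$ commute with the $Q_i^\dagger$ and $\dagger$ reverses products.
* The map $\widehat{f\circ\mathfrak m}$ is a sum of terms having $\mathfrak m(b)$ or $\mathfrak m(b')$ as an input. It is therefore divisible by $T^A$.

Put $\delta=\hat{\mathfrak n}$. By these properties, the identities of (F3) show that $\widehat D_s$ $\varepsilon$-factors through $\widehat D_t$ for all regular $s,t$ and all $\varepsilon>c|s-t|$.

We check that $\widehat D_t$ is an $A$-complex. We have $\delta^2=-\widehat{\mathfrak n\circ\mathfrak m}$. If $A=\infty$, this vanishes. Factoring through $\widehat D_0=0$ then shows that a power of $T$ is null-homotopic, so $\widehat D_t[T^{-1}]$ is acyclic.

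If $A<\infty$, then $A<A'$, and the coefficient of $T^A$ in $\delta^2(p)$ is
$$-\sum\mathfrak n^{(0)}_{r,s}(b_0,\dots,b_0,W\cdot1,b_0,\dots,b_0,p,b'_0,\dots,b'_0),$$
where $\mathfrak n^{(0)}$ is the energy-zero part of $\mathfrak n$. All coefficients here are commuting power series. So this matrix equals $W\cdot U_0$, with $U_0$ a matrix over $\mathbb R[[x,y]]$. The constant term of $U_0$ is the map $p\mapsto-\mathfrak n^{(0)}_{1,0}(1,p)=\mp p$, so $U_0$ is invertible. Since $W\neq0$, the matrix $WU_0$ is invertible over $K$. Hence $T^{-A}\delta^2$ is invertible over $\mathcal O$.

By Lemma 4.2, the function $t\mapsto\tau(\widehat D_t)\in\mathbb R/A\mathbb Z$ is Lipschitz on the set of regular times. Extend it continuously to $[0,1]$ and lift it to $\tilde\tau\colon[0,1]\to\mathbb R$ with $\tilde\tau(0)=0$. Since $\widehat D_1=0$, we have
$$\tilde\tau(1)\in A\mathbb Z.\tag{3}$$

**Step 3: the actions.** Let $\Gamma=\Gamma_L+\Gamma_{L'}$. This is a countable group containing $A\mathbb Z$. Write $\phi_t^*\lambda-\lambda=dF_t$, with $F(t,z)=F_t(z)$ smooth. Fix base points in $L$ and $L'$, and define $a\colon Z\to\mathbb R/\Gamma$ by
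$$a(t,z)=\int^{\phi_t(z)}\lambda|_L-\int^z\lambda|_{L'}-F(t,z).$$

At a regular time, Stokes' theorem shows that the area of any strip from $p$ to $q$ is congruent modulo $\Gamma$ to $\pm(a(p)-a(q))$. The sign is fixed by conventions. The exponents of $b$ and $b'$ lie in $\Gamma$. So (F2) and Lemma 4.1 give
$$\tilde\tau(t)\equiv\pm\sum_{p\in L\cap\phi_tL'}(-1)^{|p|}a(p)\pmod\Gamma .$$

Let $Z_{\le t}$ be the part of $Z$ over $[0,t]$, and put
$$\sigma(t)=\int_{Z_{\le t}}\big(\pi^*\lambda-\pi'^*\lambda-dF\big).$$
The function $\sigma$ is continuous, because the level sets of $t$ on $Z$ are finite. The integrand is a differential of $a$, in the sense that its integral along any path in $Z$ is congruent to the change in $a$. At a regular time, the oriented boundary of $Z_{\le t}$ is $\sum(-1)^{|p|}p$, up to a sign independent of $t$. After reversing the orientation of $Z$ if necessary, we conclude that
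$$\tilde\tau(t)-\sigma(t)\in\Gamma\qquad\text{for all regular }t.$$

The continuous function $\tilde\tau-\sigma$ thus takes only countably many values, so it is constant. It vanishes at $t=0$. By (3),
$$\alpha_L(\pi_*[Z])-\alpha_{L'}(\pi'_*[Z])=\sigma(1)=\tilde\tau(1)\in A\mathbb Z .$$
With Step 1, this is the assertion. ∎

## 6. Proofs of Theorems B and C

### Proof of Theorem B(1)

We first make the Liouville classes generic without changing the holomorphic discs. Choose small closed $1$-forms $\xi_i$ on $L_i$ such that
$$\sum_i(\alpha_{L_i}+[\xi_i])\colon\ \bigoplus_iH_1(L_i;\mathbb Z)/\text{torsion}\longrightarrow\mathbb R\quad\text{is injective.}\tag{4}$$
This condition excludes only countably many affine hyperplanes of classes $([\xi_i])$.

The normal bundle of $L_i$ is $J_0TL_i$, where $J_0$ is the standard complex structure. So there is a $C^2$-small compactly supported function $\rho$, vanishing on each $L_i$, such that $d^c\rho=-d\rho\circ J_0$ restricts to $\xi_i$ on $L_i$. The form $\omega'=d(\lambda+d^c\rho)$ is Kähler for $J_0$. Each $L_i$ is $\omega'$-Lagrangian, with Liouville class $\alpha_{L_i}+[\xi_i]$.

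Moser's theorem gives a compactly supported isotopy from the identity to a diffeomorphism $\psi$ with $\psi^*\omega'=\omega$. Replace $L_i$ by $\psi^{-1}(L_i)$ and use $J=\psi^*J_0$. The linking classes are unchanged, and the new Liouville classes are those in (4).

The $J$-holomorphic discs correspond to the ordinary holomorphic discs on the original $L_i$, with the same Maslov indices. If $L_i$ was monotone, the nonconstant ones have positive even Maslov index. So Proposition 3.2 gives every $L_i$ a cochain, of some level $A_i$.

By (4), $\Gamma_{L_i}\cap\Gamma_{L_j}=0$ for $i\ne j$, so the finite levels are distinct. Number the Lagrangians so that $A_1\le\dots\le A_r$. For $i<j$, Proposition 5.1 gives
$$\alpha_{L_i}(\operatorname{lk}(L_j;L_i))\pm\alpha_{L_j}(\operatorname{lk}(L_i;L_j))\in A_i\mathbb Z\subset\Gamma_{L_i}.$$
The second term therefore lies in $\Gamma_{L_i}\cap\Gamma_{L_j}=0$. By (4), $\operatorname{lk}(L_i;L_j)$ is torsion. ∎

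### Proof of Theorem B(2)

Let $L_1,L_2$ be Lagrangian tori disjoint from $L$; they may meet each other. Replace the three tori by nearby graphs of closed $1$-forms so that (4) holds for each pair $(L,L_j)$. Fix cochains of levels $A,A_1,A_2$.

If $A_j\le A$, the preceding argument gives $\operatorname{lk}(L_j;L)=0$. If $A<A_j$, it gives $\operatorname{lk}(L;L_j)=0$, and then Proposition 5.1 gives $\alpha_L(\operatorname{lk}(L_j;L))\in A\mathbb Z$. Since $\alpha_L$ is injective, both classes $\operatorname{lk}(L_j;L)$ lie in the cyclic group $\alpha_L^{-1}(A\mathbb Z)$. So any two such classes are linearly dependent. ∎

### Proof of Theorem C

We use the following form of the classification of embeddings.

**Theorem** (Haefliger–Hirsch [HH]; see [DE, §6.2]). *Let $M$ be a closed connected oriented $n$-manifold with $n\ge4$, and let $M_0$ be the complement of an open ball. Let $f_1,f_2\colon M\to\mathbb R^{2n}$ be embeddings with nowhere-zero normal fields $v_1,v_2$. Suppose that the push-off of $f_j(M)$ along $v_j$ is null-homologous in the complement of $f_j(M)$. Then $f_1$ and $f_2$ are isotopic if and only if the bundle monomorphisms $(df_j,v_j)\colon TM_0\oplus\mathbb R\to\mathbb R^{2n}$ are homotopic.*

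Let $L=f(M)$, and let $L^\pm$ be the graphs of $\pm\varepsilon\,d\theta$ in a Weinstein neighbourhood. Up to isotopy in $\mathbb C^n\setminus L$, these are the two push-offs along $\pm i\,df(\nabla\theta)$, where the gradient is taken in the induced metric. The fields $\nabla\theta$ and $\partial_\theta$ are homotopic through nowhere-zero fields, since $d\theta$ is positive on both.

As $N$ is of Hopf type and has positive dimension, $\chi(N)=0$. So $N$ has a nowhere-zero vector field $V$, and $\cos s\,\partial_\theta+\sin s\,V$ joins $\partial_\theta$ to $-\partial_\theta$. Hence $\operatorname{lk}(L^+;L)=\operatorname{lk}(L^-;L)$, and this is the class in the theorem.

Translation in the cotangent fibres carries the ordered pair $(L,L^+)$ to $(L^-,L)$ through disjoint pairs. It identifies $\operatorname{lk}(L;L^+)$ with $\operatorname{lk}(L^-;L)$. By Theorem B, one of $\operatorname{lk}(L^+;L)$ and $\operatorname{lk}(L;L^+)$ is torsion. Therefore both are.

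If $H_1(N;\mathbb Z)$ is torsion-free, the push-off is null-homologous. A homotopy $f_t$ of Lagrangian immersions gives the homotopy of monomorphisms $(df_t,\,i\,df_t(\partial_\theta))$. The Haefliger–Hirsch theorem now gives the last assertion. ∎

## 7. Proof of Theorem A

Let $f\colon T^n\to\mathbb C^n$ be a Lagrangian embedding with $n\ge3$. Let $F_f\colon T^n\to GL_n(\mathbb C)$ be the map whose columns are $\partial_1f,\dots,\partial_nf$. By Theorem C, the push-off along $i\,\partial_1f$ is null-homologous in the complement of $f(T^n)$. Consider the map to the Stiefel manifold of real $(n+1)$-frames
$$s_f=(\partial_1f,\dots,\partial_nf,\,i\,\partial_1f)\colon T^n\to V_{2n,n+1}.$$

The space $V_{2n,n+1}$ is $(n-2)$-connected. Its group $\pi_{n-1}$ is $\mathbb Z$ for odd $n$ and $\mathbb Z/2$ for even $n$. It is generated by the sphere of frames whose first $n$ vectors are fixed. Let $\iota\in H^{n-1}(V_{2n,n+1};\pi_{n-1})$ be the fundamental class, and put
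$$\kappa(f)=s_f^*\iota\in H^{n-1}(T^n;\pi_{n-1}).$$
The punctured torus retracts to the $(n-1)$-skeleton, so $\kappa(f)$ classifies the restriction of $s_f$ to it. By the Haefliger–Hirsch theorem, *for $n\ge4$ two Lagrangian embeddings of $T^n$ are smoothly isotopic if and only if they have the same $\kappa$.*

### Odd $n\ge5$

The orthogonal complements of the frames form an oriented bundle of rank $n-1$ over $V_{2n,n+1}$. On the generating sphere it restricts to $TS^{n-1}$, so its Euler class is $\pm2\iota$. Its pull-back by $s_f$ is trivialised by the projections of $i\,\partial_2f,\dots,i\,\partial_nf$. So $2\kappa(f)=0$. Since $H^{n-1}(T^n;\mathbb Z)$ is torsion-free, $\kappa(f)=0$.

### Even $n\ge6$

For any even $n$, let $E$ be the complex vector bundle over the suspension $\Sigma T^n$ with clutching function $F_f$. The primary obstruction to finding $n+1$ real independent sections of $E$ is $w_n(E)$. Over one cone, take the constant frame consisting of the standard basis of $\mathbb C^n$ followed by $i$ times its first vector. The obstruction to extending it over the other cone is $\kappa(f)$. Hence
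$$\Sigma\kappa(f)=w_n(E)=c_{n/2}(E)\bmod2.\tag{5}$$

The space $\Sigma T^n$ is homotopy equivalent to a wedge of spheres. By Bott's integrality theorem [Bt], the class $c_k$ of any complex bundle over $S^{2k}$ is divisible by $(k-1)!$. For $k=n/2\ge3$ this number is even, so $\kappa(f)=0$. This completes part 1.

### The case $n=4$

The class $\kappa(f)$ depends only on the homotopy class of $F_f$, which proves the first assertion of part 2.

Formula (5) defines $\kappa(F)\in H^3(T^4;\mathbb Z/2)$ for any map $F\colon T^4\to GL_4(\mathbb C)$. Cup products vanish on a suspension, which has three consequences.

* The class $\kappa$ is additive under pointwise products, since these correspond stably to Whitney sums.
* It vanishes on diagonal maps, so $\kappa(f_0)=0$.
* It vanishes on maps to $GL_4(\mathbb R)$, since $w_4(E_{\mathbb R}\oplus E_{\mathbb R})=w_2(E_{\mathbb R})^2$ for a real bundle $E_{\mathbb R}$.

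For a diffeomorphism $\psi$ of $T^4$ we have $F_{f\circ\psi}=(F_f\circ\psi)\cdot d\psi$. Therefore $\kappa(f\circ\psi)=\psi^*\kappa(f)$. The group $GL_4(\mathbb Z)$ acts transitively on the nonzero elements of $H^3(T^4;\mathbb Z/2)$. So two Lagrangian tori are isotopic as submanifolds exactly when their classes $\kappa$ are both zero or both nonzero.

It remains to realise $\kappa\ne0$. We use the construction of [ALP], as in [Bo, DE]. By the Gromov–Lees theorem [Ls], there is a self-transverse Lagrangian immersion $g\colon T^3\to\mathbb C^3$ with $F_g$ homotopic to a degree one map $T^3\to SU(2)\subset GL_3(\mathbb C)$. Extend $g$ to a symplectic immersion $\bar g$ of a neighbourhood of the zero section in $(T^*T^3,dp\wedge dq)$. Choose a function $h$ on $T^3$ such that $(g,h)$ is injective, and set
$$\Phi(q,u,v)=\big(\bar g(q,v\,dh_q),\ u+h(q)+iv\big)\in\mathbb C^3\times\mathbb C .$$

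Then $\Phi^*\omega=du\wedge dv$. Along $T^3\times\{0\}$ the map $\Phi$ is injective and has injective differential, so it embeds a neighbourhood. Its restriction to $T^3\times\{u^2+v^2=r^2\}$, for small $r$, is a Lagrangian embedding $f$ of $T^4$.

Scaling $h$ to zero gives a Lagrangian regular homotopy from $f$ to the product of $g$ with a circle. The bundle over $S^4$ clutched by the identity of $SU(2)$ has $c_2=\pm1$. So $\kappa(f)$ restricts to the generator of $H^3(T^3;\mathbb Z/2)$. This proves part 2.

### The case $n=3$

We use two facts from [Sk] about embeddings $f,f'$ of a closed connected oriented $3$-manifold $M$ in $\mathbb R^6$, and their Whitney invariants in $H_1(M;\mathbb Z)$. See also [Ne, §3].

* The Whitney invariants agree if and only if $f$ is isotopic to the connected sum of $f'$ with a knot $S^3\subset S^6$.
* Let $v,v'$ be normal fields with null-homologous push-offs. Then twice the difference of the Whitney invariants is Poincaré dual to $\pm(e(v^\perp)-e(v'^\perp))$, where the complements are taken in the normal bundles.

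By Theorem C we may take $v=i\,\partial_1f$. The bundle $v^\perp$ is trivialised by the projections of $i\,\partial_2f$ and $i\,\partial_3f$, and the same holds for $f_0$. Since $H_1(T^3;\mathbb Z)$ is torsion-free, $f$ and $f_0$ have the same Whitney invariant. Finally, every knot $S^3\subset S^6$ is piecewise linearly trivial [Ze]. This proves part 3. ∎
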